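\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\numberwithin{equation}{section}
\newcommand{\Area}{\mathrm{Area}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\cB}{\mathcal{B}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cU}{\mathcal{U}}

\begin{document}

\title{Sharp bounds for the number of nodal domains on certain hyperbolic surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Let $Y_q$ be the principal congruence cover of prime level $q$ of a compact arithmetic hyperbolic surface defined over $\mathbb{Q}$. For every sufficiently large fixed $q$, we prove that $L^2(Y_q)$ has an orthonormal basis of Laplacian eigenfunctions whose $j$-th member has $\asymp j$ nodal domains. This is the order of Courant's upper bound. More precisely, given $\epsilon>0$ and a large fixed $q$, in every eigenspace of large eigenvalue all but an exponentially small proportion of the eigenfunctions obey Berry's random wave model and the Bogomolny--Schmit law up to $\epsilon$. The results are unconditional.
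\end{abstract}

\section{Introduction}
Let $Y$ be a compact hyperbolic surface and let $\phi$ be a real valued function on $Y$ with
\[
\triangle\phi=-(\tfrac14+\tau^2)\phi,\qquad \tau>0 .
\]
Write $N(\phi)$ for its zero set and $n(\phi)$ for the number of its nodal domains, the components of $Y\setminus N(\phi)$. By Courant's theorem the $j$-th eigenfunction has at most $j$ nodal domains, so $n(\phi)\ll_Y\tau^2$.

Berry \cite{Be} proposed that at the scale $1/\tau$ the function $\phi$ resembles the centered Gaussian field $F$ on $\R^2$ with covariance $J_0(|\xi-\xi'|)$. Nazarov and Sodin \cite{NS1,NS2} proved that the expected number of nodal domains of $F$ inside a disc of radius $\rho$ is $(\nu+o(1))\pi\rho^2$ for a constant $\nu>0$. Following Bogomolny and Schmit \cite{BS}, one therefore expects
\begin{equation}\label{conj}
n(\phi)\sim\nu\tau^2\Area(Y).
\end{equation}

The known lower bounds on hyperbolic surfaces of finite area are far from this. Those of Ghosh, Reznikov and Sarnak \cite{GRS}, Jung and Zelditch \cite{JZ}, and Jang and Jung \cite{JJ} come from counting the intersections of $N(\phi)$ with an axis of symmetry. A fixed curve should meet $N(\phi)$ only $O(\tau)$ times. Jung \cite{Ju} proved this for geodesic circles and closed horocycles, using the criterion of Toth and Zelditch \cite{TZ}. So most nodal domains have to be found by other means. The order $\tau^2$ has been reached on flat tori \cite{Bo,BW}, and for sums of distorted plane waves on surfaces of infinite area \cite{In1}. To our knowledge it has not been reached on any compact hyperbolic surface, even along a subsequence.

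Fix an indefinite quaternion division algebra over $\mathbb{Q}$ and a maximal order $\mathcal{O}$ in it. Throughout, $q\ge5$ is a prime at which the algebra splits. Let $\Gamma_q\subset G=PSL_2(\R)$ be the image of the elements of norm one in $\mathbb{Z}+q\mathcal{O}$. Then $Y_q=\Gamma_q\backslash\mathbb{H}$ is a compact hyperbolic surface. We put probability measures on $Y_q$ and on its unit tangent bundle $X=\Gamma_q\backslash G$. For a space $V$ of real eigenfunctions, $S(V)$ is the unit sphere with its uniform probability measure.

\begin{thm}\label{main}
For every $\epsilon>0$ there are $q_0$ and $c>0$ such that the following holds for each $q\ge q_0$.
\begin{itemize}
\item[\rm(1)] Let $V$ be any real eigenspace of $\triangle$ on $Y_q$, with $\tau$ sufficiently large in terms of $q$ and $\epsilon$. Then all $\phi\in S(V)$ outside a set of measure $e^{-c\dim V}$ satisfy
\[
\Big|\frac{n(\phi)}{\tau^2\Area(Y_q)}-\nu\Big|<\epsilon .
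\]
\item[\rm(2)] $L^2(Y_q)$ has an orthonormal basis of real eigenfunctions $\phi_j$, ordered by eigenvalue, such that $|n(\phi_j)/j-4\pi\nu|<\epsilon$ for all large $j$. The $\phi_j$ can be chosen to be Hecke eigenfunctions.
\end{itemize}
\end{thm}

Two remarks clarify what is being claimed.
\begin{enumerate}
\item The surface is fixed while $\tau\to\infty$. Its eigenspaces have dimension at least $(q-1)/2$, and these dimensions are expected to stay bounded. The theorem thus uses a bounded amount of randomness to control about $\tau^2$ regions of wavelength size. On the sphere \cite{NS1}, by contrast, the dimensions grow with $\tau$ and the covariance of a random eigenfunction is known from symmetry.
\item We do not prove (\ref{conj}) itself. On a given $Y_q$ the error $\epsilon$ is small but is not shown to tend to zero. A prescribed eigenfunction, for instance one pulled back from level one, may lie in the exceptional set.
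\end{enumerate}

We deduce Theorem \ref{main} from a version of Berry's conjecture, in the formulation of \cite{ABL,In2}. For $x\in X$, viewed as an orthonormal frame, put
\[
\phi_x(\xi)=\phi(\exp_x(\xi/\tau)),\qquad\xi\in\R^2 .
\]
Let $\mathcal{L}_\phi$ be the law of $\phi_x$ in $C^1(\R^2)$ when $x$ is uniformly distributed. Call $V$ \emph{admissible} if it is a nonzero sum of real joint eigenspaces of $\triangle$ and the Hecke operators of Section \ref{sec:hecke}, all with the same $\tau$. Every eigenspace of $\triangle$ with $\tau>0$ is admissible.

\begin{thm}\label{berry}
Let $\mathcal{W}$ be a neighborhood of the law of $F$ in the weak topology. There are $q_0$ and $c>0$ such that, if $q\ge q_0$ and $V$ is admissible with $\tau$ sufficiently large in terms of $q$ and $\mathcal{W}$, then $\mathcal{L}_\phi\in\mathcal{W}$ for all $\phi\in S(V)$ outside a set of measure $e^{-c\dim V}$.
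\end{thm}

Most of the work goes into the following deterministic statement. For an orthonormal basis $\phi_1,\dots,\phi_D$ of $V$, put
\[
K_x(\xi,\xi')=\frac1D\sum_{i=1}^D\phi_{i,x}(\xi)\phi_{i,x}(\xi').
\]
\begin{thm}\label{cov}
Fix $q$ and $\xi,\xi'\in\R^2$. As $V$ runs through the admissible spaces,
\[
\limsup_{\tau\to\infty}\int_X\big|K_x(\xi,\xi')-J_0(|\xi-\xi'|)\big|\,dx\ll_{\xi,\xi'}q^{-1/2}.
\]
\end{thm}

Lindenstrauss's theorem on quantum unique ergodicity \cite{Li} gives only the weak limit of $K_x$. It would allow all the mass to lie on a set of measure $o(1)$. Equidistribution at much smaller scales has been obtained under the Lindel\"of hypothesis \cite{Hu} and for dihedral forms \cite{HK}.

Our argument starts from the fact that the absolute value of a Hecke eigenfunction satisfies $g\le(T_p+T_{p^2})g$. This is the Iwaniec--Sarnak amplifier \cite{IS}, which Bourgain and Lindenstrauss \cite{BL} used to bound the mass of tubes. We average the inequality over $p$ and expand $g$ spectrally. A zero density estimate makes the averaged operator small on all but a few representations, and an $L^6$ bound handles those few. It follows that tubes of width $1/R$ and mass greater than $R^{-7/6}$ carry little mass in total (Lemmas \ref{tubes} and \ref{coeff}).

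Any exponent larger than $1$ is enough for the $L^4$ method of Fefferman and C\'ordoba \cite{Fe,Co}, whose relation to the mass of tubes appears in the work of Blair and Sogge \cite{BlS}. After the heavy tubes are deleted, this method shows that the interference between different directions in $K_x$ has size $D^{-1/2}$. The remaining terms are treated by velocity averaging, as in \cite{GLPS}. Concentration of measure and the integral-geometric argument of \cite{NS1,NS2} then give Theorems \ref{berry} and \ref{main}.

\section{Hecke operators}\label{sec:hecke}
Let
\[
H=\begin{pmatrix}1/2&0\\0&-1/2\end{pmatrix},\qquad U_+=\begin{pmatrix}0&1\\0&0\end{pmatrix},\qquad U_-=\begin{pmatrix}0&0\\1&0\end{pmatrix}
\]
act on functions on $X$ by right differentiation, and put $a_s=\exp(sH)$. The Casimir operator $\Omega=H^2-H+U_+U_-$ agrees with $\triangle$ on functions on $Y_q$.

The letter $p$ denotes a prime $p\equiv1\pmod q$ at which the algebra splits. The elements of norm $p$ in $\mathbb{Z}+q\mathcal{O}$ form $p+1$ cosets of the units of norm one, and
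\[
T_pf(x)=p^{-1/2}\sum_\gamma f(\gamma x),\qquad T_{p^2}=T_p^2-1,
\]
where $\gamma$ runs over these cosets. These operators are self-adjoint and preserve nonnegative functions. They commute with each other, with $G$, and with the group $\Gamma_1/\Gamma_q\cong PSL_2(\mathbb{F}_q)$, where $\Gamma_1$ is the image of the norm one elements of $\mathcal{O}$.

\begin{lem}\label{mult}
Every admissible space has dimension at least $(q-1)/2$.
\end{lem}
\begin{proof}
Let $V$ be a joint eigenspace. Nontrivial representations of $PSL_2(\mathbb{F}_q)$ have dimension at least $(q-1)/2$, so suppose that $\Gamma_1$ acts trivially on $V$. Take $\phi\in V$ and $\gamma\in\mathcal{O}$ of norm $q$. Since $\gamma\Gamma_q\gamma^{-1}\subset\Gamma_1$, the function $\phi\circ\gamma$ is $\Gamma_q$-invariant. It has the same eigenvalues as $\phi$, so it lies in $V$. Hence $\phi$ is invariant under $\Gamma_1$ and $\gamma\Gamma_1\gamma^{-1}$. These generate a dense subgroup of $G$, so $\phi$ is constant, which is impossible for $\phi\neq0$.
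\end{proof}

We use the following case of the zero density estimates in \cite{BTZ,ThZ}.
\begin{thm}\label{density}
There is a constant $c_1$ with the following property. Let $n\le3$, $Q\ge2$ and $0<\alpha\le1/2$. Consider the cuspidal automorphic representations $\Pi$ of $GL_n$ over $\mathbb{Q}$ with central character of finite order and analytic conductor at most $Q$. For all but $O(Q^{c_1\alpha})$ of them, $L(s,\Pi)$ has no zero with $\mathrm{Re}(s)\ge1-\alpha$ and $|\mathrm{Im}(s)|\le Q$.
\end{thm}

\begin{lem}\label{amplifier}
There is $0<\delta_0<1/10$ with the following property. For each large $R$ there are a convex combination $\mathcal{T}$ of the operators $T_p+T_{p^2}$ with $p\le2R^{1/100}$, and a set $\Sigma$ of $O_q(R^{1/100})$ real numbers, such that
\[
\|\mathcal{T}v\|_2\ll_qR^{-\delta_0}\|v\|_2
\]
whenever $\Omega v=\omega v$ with $|\omega|\le R^3$ and $\omega\notin\Sigma$.
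\end{lem}
\begin{proof}
Put $P=R^{1/100}$ and fix a nonzero $W\ge0$ in $C_c^\infty(1,2)$. Define $\mathcal{T}$ with weights proportional to $W(p/P)\log p$. The sum of these numbers is $\asymp_qP$.

An eigenspace of $\Omega$ with $\omega\ne0$ is an orthogonal sum of irreducible representations on which each $T_p$ acts by a scalar $\lambda(p)$. By the Jacquet--Langlands correspondence, $\lambda(p)$ is the Hecke eigenvalue of a cuspidal representation $\pi$ of $PGL_2$ whose conductor is bounded in terms of $Y_q$. At a prime where the algebra ramifies, $\pi$ is a twist of the Steinberg representation. So $\pi$ is not dihedral, and $\mathrm{Ad}\,\pi$ is cuspidal on $GL_3$ \cite{GJ}.

Let $\chi$ be a Dirichlet character modulo $q$. The representations $\pi\otimes\chi$ and $\mathrm{Ad}\,\pi\otimes\chi$ have coefficients $\chi\lambda$ and $\chi(\lambda^2-1)$ at unramified primes. Each of them determines $\omega$. Their analytic conductors are at most $Q=R^C$ for an absolute constant $C\ge1$.

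Choose $\alpha\le1/20$ with $Cc_1\alpha\le1/100$. Let $\Sigma$ consist of $0$ and of those $\omega$ for which one of these representations is exceptional in Theorem \ref{density}. For the other $\omega$, the explicit formula bounds the sum of the coefficients at primes, weighted by $W(\cdot/P)\log(\cdot)$, by $O_q(P^{1-\alpha}\log^2R)$. Here the higher prime powers contribute $O(P^{9/10}\log P)$ by \cite{LRS}. Summing over $\chi$ imposes $p\equiv1\pmod q$. The lemma follows with $\delta_0=\alpha/200$.
\end{proof}

\section{Analysis on the unit tangent bundle}
\subsection{Mass in tubes}
The next lemma is proved in the appendix.
\begin{lem}\label{L6}
There is an absolute constant $k_0$ such that every smooth $v$ on $X$ with $\Omega v=\omega v$ satisfies
\[
\|v\|_6\ll_q(1+|\omega|)^{1/12}\|v\|_A,\qquad\text{where }\|v\|_A=\sum_{k\le k_0}\|H^kv\|_2 .
\]
\end{lem}

Call a nonnegative $g\in L^2(X)$ \emph{subharmonic} if $g\le(T_p+T_{p^2})g$ for all $p$. Since $|\lambda|+|\lambda^2-1|\ge1$ for real $\lambda$, the pointwise norm of a Hecke eigenfunction with values in a Hilbert space is subharmonic. By Minkowski's inequality, subharmonicity is preserved by taking $L^1$ or $L^2$ averages of right translates.

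Fix a Haar measure and a left invariant metric on $G$, and put
\[
\cB_R=\{a_sh:\ |s|\le1,\ \mathrm{dist}(h,1)\le1/R\}.
\]
For $R\ge1$, both $\cB_R$ and $\cB_R^{-1}\cB_R$ have volume $\asymp R^{-2}$.

\begin{lem}\label{tubes}
Let $\cG$ be subharmonic with $\|\cG\|_2\ll1$, and let $\mathcal{M}_R(x)=R^2\int_{\cB_R}\cG(xh)^2dh$. Then for $R\ge1$,
\[
\int_{\{\mathcal{M}_R>R^{4/5}\}}\mathcal{M}_R\,dx\ll_qR^{-\delta_0}.
\]
\end{lem}
\begin{proof}
We may assume that $R$ is large. Put
\[
g_0(x)^2=R^2\int_{\cB_R^{-1}\cB_R}\cG(xh)^2dh,\qquad g(x)=\iint g_0(xa_sh)\varphi(s)\varphi_R(h)\,ds\,dh .
\]
Here $\varphi$ is a fixed smooth probability density on $(-1,1)$, and $\varphi_R$ is a standard mollifier supported in the ball of radius $1/R$ in $G$. For $h\in\cB_R$ we have $g_0(xh)^2\ge\mathcal{M}_R(x)$. Thus $g^2\ge\mathcal{M}_R$. Moreover $g$ is subharmonic, $\|g\|_A\ll1$, and $\|\Omega^kg\|_2\ll_kR^{2k}$.

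Expand $g=\sum g_\omega$ in eigenfunctions of $\Omega$. Then $\|g_\omega\|_A\le\|g\|_A$. Take $\mathcal{T}$ and $\Sigma$ from Lemma \ref{amplifier}, and note that $\mathcal{T}$ has norm $O(R^{1/100})$ on every $L^r(X)$. We have $g\le\mathcal{T}g=g_1+g_2$, where $g_2$ collects the terms with $\omega\in\Sigma$ and $|\omega|\le R^{2.02}$.

The terms with $|\omega|>R^{2.02}$ contribute $O(R^{-10})$ in $L^2$. Hence $\|g_1\|_2\ll_qR^{-\delta_0}$. By Lemma \ref{L6},
\[
\|g_2\|_6\ll_qR^{1/100}R^{1/100}R^{2.02/12}\le R^{1/5}.
\]
Where $g>R^{2/5}$, we have $g^2\ll|g_1|^2+R^{-8/5}|g_2|^6$. Integrating this proves the lemma.
\end{proof}

\subsection{Principal series}
Identify $\mathbb{H}$ with the unit disc so that $a_s$ translates along the real diameter toward $1$. Let $K$ be the stabilizer of $0$, and let $h_z$ be the translation along a diameter that takes $0$ to $z$. Put
\[
\psi(z,\theta)=\log\frac{1-|z|^2}{|z-e^{i\theta}|^2}.
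\]
Then $\nabla_z\psi$ is the unit vector at $z$ pointing to $e^{i\theta}$. The principal series acts on $L^2(\R/2\pi\mathbb{Z},d\theta/2\pi)$ by
\[
(\pi(h)f)(\theta)=e^{(1/2+i\tau)\psi(h0,\theta)}f(h^{-1}\theta).
\]
For a normalized eigenfunction $\phi$ there is a unique isometry $f\mapsto\Phi_f$ into $L^2(X)$ with
\[
\Phi_1=\phi,\qquad\Phi_f(xh)=\Phi_{\pi(h)f}(x).
\]
It depends linearly on $\phi$, and $\Phi_f$ has the same Hecke eigenvalues as $\phi$.

Put $e_\xi(\theta)=e^{i(\xi_1\cos\theta+\xi_2\sin\theta)}$. If $z=\exp_0(\xi/\tau)$, then $\pi(h_z)1\to e_\xi$ as $\tau\to\infty$, with all derivatives and locally uniformly in $\xi$. Together with Sobolev's inequality, this gives
\begin{equation}\label{local}
\int_X|\phi_x(\xi)-\Phi_{e_\xi}(x)|^2dx\to0,\qquad\int_X\|\phi_x\|_{C^m(|\xi|\le m)}^2dx\ll_m\|\phi\|_2^2 .
\end{equation}
Put $f^*(\theta)=\overline{f(\theta+\pi)}$. The functions $e_\xi$ span a dense subspace and satisfy $e_\xi^*=e_\xi$. Since $\phi$ is real, it follows that for each fixed $f$,
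\begin{equation}\label{real}
\|\overline{\Phi_f}-\Phi_{f^*}\|_2\to0 .
\end{equation}

Write $\phi^{(n)}=\Phi_{e^{in\theta}}$. Arithmetic quantum unique ergodicity is the following theorem of Lindenstrauss \cite{Li}. By \cite{BrL}, one Hecke operator suffices for it.
\begin{thm}\label{que}
Let $\phi$ run through normalized real joint eigenfunctions on a fixed $Y_q$, with $\tau\to\infty$. For every $a\in C^\infty(X)$, the inner product $\langle a\phi,\phi^{(l)}\rangle$ tends to $\int_Xa$ if $l=0$, and to $0$ for each fixed $l\ne0$.
\end{thm}

\begin{lem}\label{weak}
In the same setting, let $f,f'$ be bounded in $L^2$. They may depend on $\tau$, provided that $\|\partial_\theta f\|_2=o(\tau)$. Then $(\Phi_f\overline{\Phi_{f'}}-\langle f,f'\rangle)\,dx\to0$ weakly as measures on $X$.
\end{lem}
\begin{proof}
The total variations are bounded, so it is enough to test against a smooth $a$ of the same $K$-type as $\phi^{(l)}$. Put $I_n=\langle a\phi^{(n)},\phi^{(n+l)}\rangle$ and $s=1/2+i\tau$. The raising and lowering operators satisfy $E^\pm\phi^{(n)}=(s\pm n)\phi^{(n\pm1)}$. Integration by parts gives
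\[
(s+n)I_{n+1}=(s+n+l)I_n+O_a(1).
\]
Hence $I_n=I_0+O_a(|n|/\tau)$. Now expand $f$ and $f'$ in Fourier series and apply Theorem \ref{que}.
\end{proof}

\section{Wave packets}\label{sec:packets}
In this section and the next, $V$ is a joint eigenspace with real orthonormal basis $\phi_1,\dots,\phi_D$. We write $\Phi_f$ for the $\mathbb{C}^D$-valued function attached to $D^{-1/2}(\phi_1,\dots,\phi_D)$, so that $\|\Phi_f\|_2=\|f\|_2$. A dot denotes the bilinear product on $\mathbb{C}^D$.

Fix smooth $f,f'$ supported in $|\theta|\le\pi/3$. Implied constants may depend on $f$ and $f'$. They are independent of $V$, and of $q$ unless this is indicated. Put $M=\sqrt\tau$ and $\langle t\rangle=1+|t|$.

\subsection{Decomposition}
Fix a disc $\cU$ about $0$ so small that the following hold for $z\in\cU$:
\begin{itemize}
\item[-] $|\partial_\theta\psi(z,\theta)|\le1/2$ for all $\theta$;
\item[-] $\pi(h_z)f$ and $\pi(h_z)f'$ are supported in $|\theta|\le1.1$;
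\item[-] the vectors $\nabla\psi(z,\theta)$ with $|\theta|\le1.2$ lie in an arc of length $2.6$.
\end{itemize}
Fix also a nonzero $\chi\ge0$ in $C_c^\infty(\cU)$, and a real $b\in C_c^\infty(-1,1)$ with $\sum_jb(t-j)^2=1$. For $\alpha=(j,k)=(j_\alpha,k_\alpha)\in\mathbb{Z}^2$, put
\[
f_\alpha(\theta)=M^{1/2}b(M\theta-j)e^{ik(M\theta-j)} .
\]
Fourier series give $\pi(h_z)f=\sum_\alpha\langle\pi(h_z)f,f_\alpha\rangle f_\alpha$, the sum being over $|j|\le1.2M$. Therefore
\begin{equation}\label{expand}
\Phi_f(xh_z)=\sum_\alpha c_\alpha(x)u_\alpha(z),\qquad c_\alpha=M^{-1}\Phi_{f_\alpha},\quad u_\alpha(z)=M\langle\pi(h_z)f,f_\alpha\rangle .
\end{equation}
Define $u'_\alpha$ in the same way from $f'$.

Put $\psi_j=\psi(\cdot,j/M)$ and $\sigma_j=\partial_\theta\psi(\cdot,j/M)$. Differentiating $|\nabla\psi|^2=1$ shows that $\nabla\psi_j\cdot\nabla\sigma_j=0$. We have $|\nabla\sigma_j|\asymp1$ on $\cU$, and the level curves of $\sigma_j$ are the geodesics ending at $e^{ij/M}$. Substituting $\theta=(j+t)/M$ and using Taylor's formula, we get
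\begin{equation}\label{shape}
u_\alpha(z)=M^{1/2}e^{iM^2\psi_j(z)}A_j\big(z,M\sigma_j(z)-k\big),
\end{equation}
where $A_j$ is smooth in the first variable and Schwartz in the second, uniformly in $j$ and $\tau$. In particular, up to an error $O(M^{-10})$ in $L^2(X\times\cU)$, we may restrict (\ref{expand}) to
\[
\mathcal{A}=\{(j,k):|j|\le1.2M,\ |k|\le M\}.
\]
All indices lie in $\mathcal{A}$ from now on.

Since $\nabla_z\partial_\theta\psi\ne0$, the standard $L^2$ bound for oscillatory integral operators shows that $v\mapsto M\langle\pi(h_z)f,v\rangle$ is uniformly bounded from $L^2(d\theta)$ to $L^2(\chi\,dz)$. Also $\|\sum t_\alpha f_\alpha\|_2^2\le\sum|t_\alpha|^2$. Hence
\begin{equation}\label{bessel}
\int\chi\Big|\sum_\alpha t_\alpha u_\alpha\Big|^2\ll\sum_\alpha|t_\alpha|^2 .
\end{equation}

Put
\[
w_\alpha=\langle M\sigma_j-k\rangle^{-10},\qquad\kappa(\alpha,\beta)=\frac{M}{1+|\alpha-\beta|}.
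\]
Let $\alpha=(j,k)$ and $\beta=(j',k')$. We have $\int_\cU w_\alpha\ll1/M$ and $M|\sigma_j-\sigma_{j'}|\ll|j-j'|$. So for a large constant $C$,
\begin{equation}\label{apart}
M^2\int_\cU w_\alpha w_\beta\ll M|k-k'|^{-10}\qquad\text{if }|k-k'|\ge C\langle j-j'\rangle .
\end{equation}
If $j\ne j'$, the map $(M\sigma_j,M\sigma_{j'})$ is injective on $\cU$ and has Jacobian $\asymp M|j-j'|$. In all cases, therefore,
\begin{equation}\label{overlap}
M^2\int_\cU w_\alpha w_\beta\ll\kappa(\alpha,\beta).
\end{equation}

\subsection{Almost orthogonality}
\begin{lem}\label{four}
For four indices $\alpha_i=(j_i,k_i)$, put
\[
d=\min\big(|j_1-j_3|+|j_2-j_4|,\ |j_1-j_4|+|j_2-j_3|\big).
\]
Then
\[
\int\chi\,u_{\alpha_1}u_{\alpha_2}\overline{u_{\alpha_3}u_{\alpha_4}}\ll M^2\langle d\rangle^{-20}\int_\cU w_{\alpha_1}w_{\alpha_2}w_{\alpha_3}w_{\alpha_4}.
\]
The same holds with any of the $u$ replaced by $u'$.
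\end{lem}
\begin{proof}
We may assume $d\ge1$. Put $L=\max_i|j_i-j_1|$, so that $1\le L\ll M$. On $\cU$ use the coordinates $(y_1,y_2)=(M\sigma_{j_1},L\psi_{j_1})$, in which $L\partial_{y_2}=\nabla\psi_{j_1}$.

The function $\nabla\psi_{j_1}\cdot\nabla\psi(\cdot,\theta)-1$ vanishes to second order at $\theta=j_1/M$. It follows that each $M\sigma_{j_i}$ has bounded $y$-derivatives of all positive orders. It also follows that the phase
\[
\Theta=M^2(\psi_{j_1}+\psi_{j_2}-\psi_{j_3}-\psi_{j_4})
\]
has bounded $y$-derivatives of all orders at least two. By (\ref{shape}) and repeated integration by parts, it suffices to prove $|\nabla_y\Theta|\gg d$.

Let $\vartheta_i=O(L/M)$ be the angle from $\nabla\psi_{j_1}$ to $\nabla\psi_{j_i}$. Write
\[
Z=e^{i\vartheta_1}+e^{i\vartheta_2}-e^{i\vartheta_3}-e^{i\vartheta_4}=2e^{im}\cos r-2e^{im'}\cos r',
\]
where $m,m'$ are the midpoints of the two pairs and $r,r'\in[0,1.3]$ are their half-differences. Then
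\[
|\nabla_y\Theta|\asymp S:=M|\mathrm{Im}Z|+M^2L^{-1}|\mathrm{Re}Z| .
\]
Rotating $Z$ through an angle $O(L/M)$ changes $S$ by a bounded factor, so we may use $e^{-im}Z$. Its imaginary part gives $M|m-m'|\ll S$. Its real part is $2(\cos r-\cos r')+O(|m-m'|^2)$, and so
\[
M^2L^{-1}|r-r'|(r+r')\ll S .
\]
Now $L\ll M(r+r'+|m-m'|)$ and $|r-r'|\ll L/M$. Hence $M|r-r'|\ll S$. Finally $d\ll M(|m-m'|+|r-r'|)\ll S$.
\end{proof}

\begin{lem}\label{square}
For any vectors $t_\alpha\in\mathbb{C}^D$ and any $J\ge1$,
\begin{align}
\int\chi\Big|\sum_{\alpha,\beta}(t_\alpha\cdot t_\beta)u_\alpha u'_\beta\Big|^2&\ll\sum_{\alpha,\beta}|t_\alpha\cdot t_\beta|^2\kappa(\alpha,\beta),\label{sum}\\
\int\chi\Big|\sum_{|j_\alpha-j_\beta|>J}(t_\alpha\cdot\overline{t_\beta})u_\alpha\overline{u'_\beta}\Big|^2&\ll\sum_{\alpha,\beta}\Big(|t_\alpha\cdot\overline{t_\beta}|^2+\frac{|t_\alpha|^2|t_\beta|^2}{J}\Big)\kappa(\alpha,\beta).\label{diff}
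\end{align}
\end{lem}
\begin{proof}
Expand the square, with indices $\alpha,\beta,\alpha',\beta'$, and apply Lemma \ref{four}. Since $\sum_kw_{(j,k)}\ll1$, we have pointwise
\[
\sum_{\alpha',\beta'}\big\langle|j_\alpha-j_{\alpha'}|+|j_\beta-j_{\beta'}|\big\rangle^{-20}w_{\alpha'}w_{\beta'}\ll1 .
\]
The same holds with $\alpha'$ and $\beta'$ exchanged. The inequality $2|aa'|\le|a|^2+|a'|^2$ and (\ref{overlap}) now give (\ref{sum}).

In (\ref{diff}), one of the two expressions in the definition of $d$ is handled in the same way. The other is $|j_\alpha-j_\beta|+|j_{\alpha'}-j_{\beta'}|$. Its contribution is
\[
\ll M^2\int_\cU\Big(\sum_{|j_\alpha-j_\beta|>J}\frac{|t_\alpha||t_\beta|w_\alpha w_\beta}{\langle j_\alpha-j_\beta\rangle^{10}}\Big)^2\ll\frac{M^2}J\int_\cU\Big(\sum_\alpha|t_\alpha|^2w_\alpha\Big)^2,
\]
and we apply (\ref{overlap}) again.
\end{proof}

\subsection{Distribution of the coefficients}
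For each power of two $R\in[1,M]$, partition $\mathcal{A}$ by a grid of squares of side $M/R$. Call the pieces $R$-squares, and put $\mu_x(Q)=\sum_{\alpha\in Q}|c_\alpha(x)|^2$. An $R$-square $Q$ is \emph{heavy} at $x$ if $\mu_x(Q)>R^{-7/6}$.

\begin{lem}\label{coeff}
\begin{itemize}
\item[\rm(1)] If $\tau$ is large in terms of $q$ and $R$, then for every $x$, every $R$-square $Q$ and every unit vector $e\in\mathbb{C}^D$,
\[
\sum_{\alpha\in Q}|c_\alpha(x)\cdot e|^2\ll D^{-1}R^{-2}.
\]
In particular $\mu_x(Q)\ll R^{-2}$.
\item[\rm(2)] Uniformly for $R\le M$, the heavy $R$-squares satisfy
\[
\int_X\sum_{Q\text{\rm\ heavy at }x}\mu_x(Q)\,dx\ll_qR^{-\delta_0}.
\]
\end{itemize}
\end{lem}
\begin{proof}
We first dominate all the coefficients by one subharmonic function. Let $C_0$ be a large absolute constant. Choose an orthonormal basis $v_n$ of the Sobolev space $H_0^1(-C_0,C_0)$ consisting of smooth functions of compact support. Then $\sum\|v_n\|_{L^2}^2<\infty$. Write $v^M(\theta)=M^{1/2}v(M\theta)$ and
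\[
\cG=\Big(\sum_n|\Phi_{v_n^M}|^2\Big)^{1/2}.
\]
This function is subharmonic and $\|\cG\|_2\ll1$. For any $v\in H^1_0(-C_0,C_0)$, we have $|\Phi_{v^M}|\le\|v\|_{H^1}\cG$ almost everywhere.

For $h\in G$, define $\theta(h)$ by $h\cdot1=e^{i\theta(h)}$, and put $\sigma(h)=\partial_\theta\psi(h0,\theta(h))$. Up to normalization these are the Iwasawa coordinates on the space $G/\{a_s\}$ of oriented geodesics. Using a smooth section, choose $h_\alpha$ with coordinates $(j/M,k/M)$.

If $h\in h_\alpha\cB_M$, then $\theta(h)=j/M+O(1/M)$ and $\partial_\theta\psi(h0,j/M)=k/M+O(1/M)$. Therefore $kt-M^2\psi(h0,(j+t)/M)$ has bounded derivative on $|t|\le1$. It follows that $\pi(h)^{-1}f_\alpha=v^M$, with $v$ supported in $(-C_0,C_0)$ and $\|v\|_{H^1}\ll1$. Thus $|\Phi_{f_\alpha}(x)|\ll\cG(xh)$ almost everywhere, and averaging over $h$ gives
\[
|c_\alpha(x)|^2\ll\int_{h_\alpha\cB_M}\cG(xh)^2dh .
\]
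The sets $h_\alpha\cB_M$ have bounded overlap. For $\alpha\in Q$ they lie in $h_Q\cB_{R/C}$, where $h_Q$ is any one of these $h_\alpha$ and $C$ is absolute. So for almost every $x$,
\begin{equation}\label{dominate}
\mu_x(Q)\ll\int_{\cB_{R/C}}\cG(xh_Qh)^2dh\ll R^{-2}\mathcal{M}_{R/C}(xh_Q).
\end{equation}
If $Q$ is heavy and $R$ is large, then $\mathcal{M}_{R/C}(xh_Q)>R^{4/5}$. There are $O(R^2)$ squares, so Lemma \ref{tubes} gives (2). For bounded $R$, (2) is immediate from (\ref{dominate}).

For (1) we may assume that $e$ is real. Then $D^{1/2}c_\alpha\cdot e$ are the coefficients of the normalized eigenfunction $\sum e_i\phi_i$. Apply (\ref{dominate}) with $\cG$ formed from this scalar function. By Lemma \ref{weak}, $\cG^2dx$ tends weakly to an absolute constant times $dx$, along any sequence of such eigenfunctions. Since $X$ is compact, the integral in (\ref{dominate}) is $O(R^{-2})$ for large $\tau$, uniformly in $x$, $Q$ and $e$. The bound extends to every $x$ because the $c_\alpha$ are continuous.
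\end{proof}

\section{Covariance}
\begin{lem}\label{key}
For $f,f'$ as in Section \ref{sec:packets},
\[
\limsup_{\tau\to\infty}\Big(\big\|\Phi_f\cdot\overline{\Phi_{f'}}-\langle f,f'\rangle\big\|_{L^1(X)}+\big\|\Phi_f\cdot\Phi_{f'}\big\|_{L^1(X)}\Big)\ll q^{-1/2}.
\]
\end{lem}
\begin{proof}
By invariance of the measure, we may evaluate both products at $xh_z$ and estimate them in $L^1(dx\,\chi(z)dz)$. Fix $J\ge1$ and a power of two $R_0\ge2$, and let $\tau$ be large.

\emph{Deleting heavy squares.} Put $t_\alpha(x)=0$ if $\alpha$ lies in an $R$-square that is heavy at $x$ for some $R\ge R_0$. Otherwise put $t_\alpha(x)=c_\alpha(x)$. By Lemma \ref{coeff}(2),
\[
\int_X\sum_\alpha|c_\alpha-t_\alpha|^2dx\ll_qR_0^{-\delta_0}.
\]
By (\ref{bessel}) and the Cauchy--Schwarz inequality, replacing $c_\alpha$ by $t_\alpha$ changes each product by $O_q(R_0^{-\delta_0/2})$ in $L^1$. The next two steps are uniform in $x$.

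\emph{Distinct directions.} Lemma \ref{coeff}(1) with $R=1$ gives $\sum|t_\alpha|^2\ll1$. Up to a constant, $\kappa(\alpha,\beta)$ is at most the sum of those powers of two $R\le M$ for which $|\alpha-\beta|\le4M/R$. For given $\alpha$ and $R$, such $\beta$ lie in $O(1)$ of the $R$-squares. Use Lemma \ref{coeff}(1) when $R<R_0$, and the definition of $t_\beta$ when $R\ge R_0$. We obtain
\begin{align*}
\sum_{\alpha,\beta}\big(|t_\alpha\cdot t_\beta|^2+|t_\alpha\cdot\overline{t_\beta}|^2\big)\kappa(\alpha,\beta)&\ll\sum_{R<R_0}\frac1{DR}+\sum_{R\ge R_0}R^{-1/6}\\
&\ll q^{-1}+R_0^{-1/6},
\end{align*}
by Lemma \ref{mult}. In the same way, for $1\le R\le M$ and fixed $C$,
\begin{equation}\label{energy}
\sum_{|\alpha-\beta|\le CM/R}|t_\alpha|^2|t_\beta|^2\kappa(\alpha,\beta)\ll_CR^{-1/6}.
\end{equation}
In particular, the sum over all pairs is $O(1)$. So the left sides of (\ref{sum}) and (\ref{diff}) are
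\begin{equation}\label{off}
\ll q^{-1}+R_0^{-1/6}+J^{-1}.
\end{equation}
Letting $\tau\to\infty$ and then $R_0,J\to\infty$ proves the assertion for $\Phi_f\cdot\Phi_{f'}$.

\emph{Nearly equal directions.} The remaining part of $\chi\,\Phi_f\cdot\overline{\Phi_{f'}}$ is $E=\sum_jE_j$, where
\[
E_j=\chi\sum_{j_\alpha=j}\ \sum_{|j_\beta-j|\le J}(t_\alpha\cdot\overline{t_\beta})u_\alpha\overline{u'_\beta}.
\]
We regard these as functions on the Euclidean plane. We claim that for fixed $R$ and $|\zeta|\le c/R$, with $c>0$ small,
\begin{equation}\label{compact}
\|E(\cdot+\zeta)-E\|_2^2\ll_JR^{-1/6}+R^3|\zeta|+o(1)\qquad(\tau\to\infty).
\end{equation}
Let $\partial_{(j)}$ denote differentiation along $\nabla\psi_j$. For $|j'-j|\le J$, both $M^2\partial_{(j)}(\psi_j-\psi_{j'})$ and $M\partial_{(j)}\sigma_{j'}$ are $O_J(1)$. Hence (\ref{shape}) gives
\begin{equation}\label{transport}
|E_j|+|\partial_{(j)}E_j|\ll_Jm_j:=M\sum_{|j_\alpha-j|\le J}|t_\alpha|^2\langle M\sigma_j-k_\alpha\rangle^{-10}.
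\end{equation}
The weights in this sum are $\asymp_Jw_\alpha$.

Split the range of $j$ into blocks of length $M/R$ and expand the square in (\ref{compact}). The terms from equal or adjacent blocks contribute
\[
\ll\sum_{\text{blocks}}\Big\|\sum_{j\in\text{block}}E_j\Big\|_2^2\ll_JR^{-1/6}+o(1).
\]
Here we used (\ref{transport}), followed by (\ref{overlap}) and (\ref{energy}) when $|k_\alpha-k_\beta|\ll M/R$, and by (\ref{apart}) otherwise.

In the other terms $|j-l|\ge M/R$. Put $\Lambda_{jl}(\zeta)=\int E_j(z+\zeta)\overline{E_l(z)}\,dz$. The pair $(j,l)$ contributes $2\Lambda_{jl}(0)-\Lambda_{jl}(\zeta)-\Lambda_{jl}(-\zeta)$. The vector fields $\nabla\psi_j(z+\zeta)$ and $\nabla\psi_l(z)$ have determinant $\gg1/R$ in absolute value. So each coordinate vector field is a combination of them whose coefficients are $O(R^2)$ in $C^1$. Differentiate $\Lambda_{jl}$, use this combination, and move the second field onto $E_l$ by parts. By (\ref{transport}),
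\[
|\nabla\Lambda_{jl}(\zeta)|\ll_JR^2\int m_j(z+\zeta)m_l(z)\,dz\ll R^3\sum_{|j_\alpha-j|\le J}|t_\alpha|^2\sum_{|j_\beta-l|\le J}|t_\beta|^2 .
\]
The integral is over a disc in $\cU$ containing the support of $\chi$. The last bound holds because $\sigma_j(z+\zeta)$ is monotone along each level curve of $\sigma_l$, with derivative $\gg1/R$ in absolute value. Summing over $j$ and $l$ proves (\ref{compact}).

\emph{Conclusion.} Put $\Psi=\Phi_f\cdot\overline{\Phi_{f'}}-\langle f,f'\rangle$ and $\Delta_x(z)=\chi(z)\Psi(xh_z)$. We first check that for each $\varphi\in C_c^\infty(\cU)$,
\begin{equation}\label{slice}
\int_X\Big|\int\varphi(z)\Psi(xh_z)\,dz\Big|\,dx\to0 .
\end{equation}
The group $K$ acts on $f$ and $f'$ by rotation. Thus $\|\Psi(\cdot\,k)-\Psi\|_1\to0$ as $k\to1$ in $K$, uniformly in $\tau$. With an arbitrarily small error, we may therefore insert a smooth average over $k$ near $1$. The inner integral then becomes the convolution of $\Psi$ with a fixed function in $C_c^\infty(G)$. This tends to zero uniformly by Lemma \ref{weak}, which proves (\ref{slice}).

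Let $\varphi_r$ be a mollifier on the plane at scale $r\le c/R$. By (\ref{slice}) and dominated convergence, $\int_X\|\Delta_x*\varphi_r\|_1dx\to0$. The function $\Delta_x$ equals $E-\chi\langle f,f'\rangle$ plus the errors estimated in the first two steps. Using (\ref{off}) and (\ref{compact}) to bound $\Delta_x-\Delta_x*\varphi_r$, we find
\begin{align*}
\limsup_{\tau\to\infty}\|\Psi\|_1\ll{}&q^{-1/2}+R_0^{-1/12}+J^{-1/2}+O_q(R_0^{-\delta_0/2})\\
&+O_J\big(R^{-1/12}+R^{3/2}r^{1/2}\big).
\end{align*}
Let $r\to0$, then $R\to\infty$, and finally $J,R_0\to\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{cov}]
The kernel $K_x$ of an admissible space is a convex combination of the kernels of joint eigenspaces. So we may assume that $V$ is a joint eigenspace. We have $\langle e_\xi,e_{\xi'}\rangle=J_0(|\xi-\xi'|)$, and by (\ref{local}) we may replace $K_x(\xi,\xi')$ by $\Phi_{e_\xi}\cdot\overline{\Phi_{e_{\xi'}}}$.

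With a fixed partition of unity, split $e_\xi$ and $e_{\xi'}$ into smooth pieces $f$ and $f'$ supported in arcs of length $\pi/6$. If the centers of the two arcs are within $\pi/2$ of each other, a rotation puts both in $|\theta|\le\pi/3$, and the first bound of Lemma \ref{key} applies. Otherwise $\langle f,f'\rangle=0$, and a rotation puts the supports of $f$ and $f'^*$ in $|\theta|\le\pi/3$. By (\ref{real}), $\Phi_f\cdot\overline{\Phi_{f'}}=\Phi_f\cdot\Phi_{f'^*}+o(1)$ in $L^1$, and the second bound applies.
\end{proof}

\section{Nodal domains}
\subsection{Random waves}
\begin{proof}[Proof of Theorem \ref{berry}]
Consider bounded functionals $\mathcal{F}$ on $C^1(\R^2)$ which are Lipschitz for the $C^1$ norm on some disc. They generate the weak topology on probability measures. So it is enough to treat finitely many conditions of the form
\[
\Big|\int_X\mathcal{F}(\phi_x)\,dx-\mathbb{E}\mathcal{F}(F)\Big|<\epsilon .
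\]

We first show that the mean of the integral over $S(V)$ is within $\epsilon/2$ of $\mathbb{E}\mathcal{F}(F)$, when $q$ is large and $\tau$ is large in terms of $q$. Suppose not. By Theorem \ref{cov} there is a sequence of counterexamples, with $q\to\infty$ and $\tau\to\infty$, along which
\[
\int_X|K_x(\xi,\xi')-J_0(|\xi-\xi'|)|\,dx\to0\qquad\text{for all }\xi,\xi'\in\mathbb{Q}^2 .
\]
Let $\phi=D^{-1/2}\sum\zeta_i\phi_i$ with independent standard Gaussians $\zeta_i$, and let $x$ be uniform and independent of them. Given $x$, the field $\phi_x$ is centered Gaussian with covariance $K_x$. Hence its finite-dimensional distributions at rational points converge to those of $F$. By (\ref{local}) the laws are tight in $C^1(\R^2)$, so $\phi_x\to F$ in law. By Lemma \ref{mult}, $\|\phi\|_2\to1$ in probability. The same convergence therefore holds for $\phi/\|\phi\|_2$, which is uniform on $S(V)$. This is a contradiction.

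By (\ref{local}) again, $\phi\mapsto\int_X\mathcal{F}(\phi_x)\,dx$ is Lipschitz on $S(V)$, with a constant depending only on $\mathcal{F}$. L\'evy's concentration inequality shows that it is within $\epsilon/2$ of its mean outside a set of measure $2e^{-c'D}$, where $c'>0$ depends only on $\mathcal{F}$ and $\epsilon$. Since $D\ge(q-1)/2$, the theorem follows after increasing $q_0$.
\end{proof}

\subsection{Counting}
\begin{proof}[Proof of Theorem \ref{main}]
For $v\in C^1(\R^2)$, let $n_\rho(v)$ be the number of nodal domains contained in the disc $|\xi|<\rho$. Let $n_\rho^*(v)$ be the number of components of $\{|\xi|<\rho:v(\xi)\ne0\}$.

Almost surely the zero set of $F$ is regular and transversal to the circle $|\xi|=\rho$. So both functionals are almost surely constant near $F$. Moreover $n_\rho^*(F)-n_\rho(F)$ is at most one plus the number of zeros on this circle, and the latter has expectation $O(\rho)$ by the Kac--Rice formula. Thus
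\begin{equation}\label{NS}
\mathbb{E}n_\rho(F)\sim\mathbb{E}n_\rho^*(F)\sim\nu\pi\rho^2\qquad(\rho\to\infty).
\end{equation}

Let $\tau$ be large in terms of $q$ and $\rho$. The discs $B(z)$ of radius $\rho/\tau$ in $Y_q$ are embedded and have area $a\sim\pi\rho^2/\tau^2$. By the Faber--Krahn inequality for small domains \cite{BM}, every nodal domain of $\phi$ has area at least $\tau^{-2}$.

The centers $z$ for which $B(z)$ contains a given nodal domain form a set of area at most $a$. Hence
\begin{equation}\label{lower}
\frac{n(\phi)}{\Area(Y_q)}\ge\frac1a\int_Xn_\rho(\phi_x)\,dx .
\end{equation}
For the upper bound, fix $0<\delta<1$ and $L\ge1$. Call $z$ bad if $n_\rho^*(\phi_x)>L$ for the frames $x$ over $z$. Let $\mathcal{Z}$ be the set of $z$ such that more than a proportion $\delta$ of $B(z)$ is bad. Its area is at most $\delta^{-1}$ times the area of the bad set, and it contains at most $\tau^2\Area(\mathcal{Z})$ nodal domains. Every other nodal domain meets $B(z)$ for a set of centers $z$ which are not bad and has area at least $(1-\delta)a$. Therefore
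\begin{equation}\label{upper}
\frac{n(\phi)}{\Area(Y_q)}\le\frac1{(1-\delta)a}\int_X\min(n_\rho^*(\phi_x),L)\,dx+\frac{\tau^2}\delta\,\mathcal{L}_\phi\{n_\rho^*>L\}.
\end{equation}

Given $\epsilon$, choose $\delta$ small and $\rho$ large. Then choose $L$ so that $\mathbb{P}(n_\rho^*(F)>L)<\delta^2$. By (\ref{NS}) and the portmanteau theorem, there is a neighborhood $\mathcal{W}$ of the law of $F$ such that (\ref{lower}) and (\ref{upper}) give
\[
\Big|\frac{n(\phi)}{\tau^2\Area(Y_q)}-\nu\Big|<\frac\epsilon{20}
\]
whenever $\mathcal{L}_\phi\in\mathcal{W}$ and $\tau$ is large. Theorem \ref{berry} now proves (1), with $\epsilon/20$ in place of $\epsilon$, for every admissible $V$.

Finally, let $V$ be a joint eigenspace of dimension $D$ with $\tau$ large. Each member of a Haar random orthonormal basis of $V$ is uniform on $S(V)$. So the probability that some member is exceptional is at most $De^{-cD}$. By Lemma \ref{mult} this is less than $1$ once $q_0$ is large enough. Choose a basis without exceptional members in each such $V$, and choose any bases in the finitely many remaining joint eigenspaces. Weyl's law $\tau_j^2\Area(Y_q)\sim4\pi j$ gives (2).
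\end{proof}

\section{Appendix}
\subsection{The $L^6$ bound}
We prove Lemma \ref{L6}. Constants here may depend on $X$. We use the two-dimensional case of the theorem of Koch, Tataru and Zworski \cite{KTZ}, which is as follows. Let $P$ be a semiclassical operator on $\R^2$ with real principal symbol $p(t,\zeta)$, and let $w$ be localized in a fixed compact subset of phase space. Suppose that the curves $\{\zeta:p(t,\zeta)=0\}$ are regular and have nonzero curvature there. Then
\begin{equation}\label{ktz}
\|w\|_6\ll\hbar^{-1/6}\big(\|w\|_2+\hbar^{-1}\|Pw\|_2\big).
\end{equation}

We may assume that $v$ has mean zero. By ergodicity of the horocycle flow, the self-adjoint operator $S=-iU_+$ is injective on functions of mean zero. Take a dyadic decomposition $v=\sum_{j\in\mathbb{Z}}v_j$, where $v_j=\varphi(2^{-j}S)v$ and $\varphi$ is smooth and supported in $1/2\le|t|\le2$. The Littlewood--Paley inequality, transferred from $\R$ to the horocycle flow, gives
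\[
\|v\|_6^2\ll\sum_j\|v_j\|_6^2 .
\]
Since $[H,\varphi(2^{-j}S)]=(t\varphi')(2^{-j}S)$, we also have $\sum_j\|v_j\|_A^2\ll\|v\|_A^2$. So it suffices to treat one $v_j$.

Right translation by $a_s$ preserves both norms in the lemma and dilates $S$. Put $\hbar=\min(1,|\omega|^{-1/2})$. We may therefore assume that the $S$-spectrum of $v$ lies in $\{1/2\le\hbar|t|\le2\}$.

Smooth solutions of $\Omega v=\omega v$ with this property are preserved by $H$ and $U_+$. They are also preserved by $U_-$, because
\[
U_+(U_-v)=(\omega-H^2+H)v
\]
and $U_-v$ has mean zero. The same identity gives $\|\hbar U_-v\|_2\ll\sum_{k\le2}\|H^kv\|_2$. By iteration, every monomial of degree at most $10$ in $H$, $\hbar U_+$ and $\hbar U_-$, applied to $v$, has $L^2$ norm $O(\|v\|_A)$, provided that $k_0$ is large enough. If $\hbar\gg1$, Sobolev's inequality finishes the proof. So let $\hbar$ be small and normalize $\|v\|_A=1$.

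In the local coordinates $x\exp(t_1U_-)\exp(t_2U_+)a_s$, we have
\[
H=\partial_s,\qquad U_+=e^s\partial_2,\qquad U_-=e^{-s}(\partial_1+t_2^2\partial_2+2t_2\partial_s),
\]
and hence
\[
\Omega=\partial_1\partial_2+t_2^2\partial_2^2+2t_2\partial_2(1+\partial_s)+\partial_s^2+\partial_s .
\]
Let $w(t_1,t_2)$ be the restriction of $v$ to $s=0$, multiplied by a fixed smooth cutoff. The derivative bounds above and Sobolev's inequality in $s$ give, uniformly in $x$,
\[
\|w\|_2\ll1,\qquad\|Pw\|_2\ll\hbar,\qquad P=-\hbar^2(\partial_1\partial_2+t_2^2\partial_2^2-\omega).
\]
The symbol of $P$ is $\zeta_1\zeta_2+t_2^2\zeta_2^2\pm1$. For each $t$ its zero set is a hyperbola.

By the restriction on the $S$-spectrum, the part of $w$ with $|\zeta_2|\notin[1/4,4]$ is negligible. On the remaining range, $P$ is elliptic of order one in $\zeta_1$ when $|\zeta_1|$ is large. Applying a fixed compactly supported frequency cutoff, we get $w=w_1+w_2$, where $w_1$ is localized and
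\[
\|w_1\|_2+\hbar^{-1}\|Pw_1\|_2\ll1,\qquad\|w_2\|_2+\|\hbar\nabla w_2\|_2\ll\hbar .
\]
Sobolev's inequality gives $\|w_2\|_6\ll\hbar^{1/3}$, and (\ref{ktz}) gives $\|w_1\|_6\ll\hbar^{-1/6}$. The integral of $\|w\|_6^6$ over $x\in X$ is a fixed positive multiple of $\|v\|_6^6$. Therefore $\|v\|_6\ll\hbar^{-1/6}=|\omega|^{1/12}$. \qed

\end{document}
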